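\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ab}{\mathrm{ab}}
\newcommand{\conn}{\mathrm{conn}}
\newcommand{\br}{\mathrm{Br}}
\newcommand{\braz}{\mathrm{Br}_{\mathrm{Az}}}
\newcommand{\pic}{\mathrm{Pic}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\vA}{\mathbf{A}}
\newcommand{\ZA}{\mathrm{Z}_{0,\mathbf{A}}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
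\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\CT}{Colliot-Th{\'e}l{\`e}ne}
\newcommand{\BM}{Brauer--Manin}

\begin{document}

\title[Abelianized Descent for 0-Cycles]{A Short Proof of the Abelianized Descent Theorem for 0-Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brauer--Manin obstruction, 0-cycles, descent obstruction, Azumaya algebras}

\begin{abstract}
Zhang attached an abelianized descent obstruction for 0-cycles to torsors under connected linear groups, and identified it with the \BM\ obstruction. We give a short proof of this theorem. Once a reductive group is covered by the product of a simply connected group and a quasi-trivial torus, the abelianization map becomes an ordinary connecting map, and the comparison follows from class field theory.

The argument needs Brauer classes to come from Azumaya algebras, which Gabber's theorem provides on quasi-projective varieties. To reach the stated generality, we deduce this for all smooth varieties in characteristic 0 from the affine case, by an elementary gluing argument.
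\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$, with set of places $\Omega_k$ and ring of ad\`eles $\vA$. Varieties are separated and of finite type over a field, and they need not be quasi-projective. For a variety $X$, we write $\br(X)=\rH^2_{\text{\'et}}(X,\bG_m)$, and $\braz(X)$ for the subgroup of classes of Azumaya algebras.

Suppose that $X$ is smooth and geometrically integral over $k$. \CT\ \cite{CT95} extended Manin's pairing between $\br(X)$ and $X(\vA)$ to a pairing
\[
\langle\cdot,\cdot\rangle_{\mathrm{BM}}:\br(X)\times\ZA(X)\rightarrow\bQ/\bZ
\]
with the group of adelic 0-cycles. A superscript $B\subseteq\br(X)$ indicates the elements orthogonal to $B$, and we shorten the superscript $\br(X)$ to $\br$.

A torsor $f:Y\rightarrow X$ under a linear group $G$ cuts out the set $X(\vA)^f$ of adelic points at which the family of fibres of $f$ comes from $\rH^1(k,G)$. Let $X(\vA)^{\conn}$ be the intersection of these sets over all torsors under connected linear groups. For rational points, Harari obtained the following comparison.

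\begin{theorem}[\cite{Har02}, Th\'eor\`eme 2 and Remarque 4]
If $X$ is a smooth, quasi-projective and geometrically integral $k$-variety, then $X(\vA)^{\br}=X(\vA)^{\conn}$.
\end{theorem}

Evaluating a torsor on a 0-cycle requires corestriction maps, which the pointed sets $\rH^1(K,G)$ lack. Zhang \cite{Zha25} replaced these sets by Borovoi's groups $\rH^1_{\ab}(K,G)$, and so defined subgroups $\ZA(X)^f_{\ab}$ and their intersection $\ZA(X)^{\conn}_{\ab}$; see Definition \ref{def}. Our purpose is to give a simpler proof of the main theorem of that paper, \cite[Theorem 1.4]{Zha25}.

\begin{theorem}[Theorem \ref{main}]\label{main-copy}
For every smooth and geometrically integral variety $X$ over a number field $k$,
\[
\ZA(X)^{\br}=\ZA(X)^{\conn}_{\ab}.
\]
\end{theorem}

The proof in \cite[Sections 3 and 4]{Zha25} passes through the arithmetic of non-abelian cohomology. It starts from Kottwitz's exact sequence \cite{Kot86}
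\[
\rH^1(k,G)\rightarrow\bigoplus_{v}\rH^1(k_v,G)\rightarrow\mathrm{Hom}(\pic(G),\bQ/\bZ)
\]
and transfers it to $\rH^1_{\ab}$ by Borovoi's surjectivity theorems \cite[Section 5]{Bor98}. These results rest on the work of Kneser, Harder and Chernousov on semisimple groups. The proof also uses $z$-extensions to commute corestriction with connecting maps, the description of $\pic(G)$ by central extensions, and the exact sequence $\pic(G)\rightarrow\br(X)\rightarrow\br(Y)$. The later papers \cite{BGN26} and \cite{Bal26} study a different descent set, due to Balestrieri and Berg \cite{BB24}, on quasi-projective varieties. Balestrieri \cite{Bal26} identifies its connected version with the \BM\ set, and compares it with the abelianized set by quoting \cite{Zha25}.

We use none of these tools. For $G$ reductive, we take a central extension
\[
1\rightarrow M\rightarrow G^{sc}\times R\rightarrow G\rightarrow1
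\]
with $R$ a quasi-trivial torus. A torsor $f$ then has a class $\delta f\in\rH^2(X,M)$, and the abelianized evaluation of $f$ turns out to be the usual evaluation of $\delta f$. Since $M$ is commutative, compatibility with corestriction is automatic, and Poitou--Tate duality for $M$ gives
\[
\ZA(X)^{\br}\subseteq\ZA(X)^{\conn}_{\ab}\subseteq\ZA(X)^{\braz(X)}.
\]
This description of $\rH^1_{\ab}$ is a variant of \CT's description by flasque resolutions \cite{CT08}; here $M$ need not be flasque, or even a torus. For rational points, obstructions from commutative classes of degree 2 were already compared with the Brauer group in \cite{Har02}.

When $X$ is quasi-projective, the proof ends here by Gabber's theorem that $\braz(X)=\br(X)$; see \cite{dJ} or \cite[Theorem 4.2.1]{CTS21}. That theorem is invoked for arbitrary smooth $X$ in \cite[Lemma 4.6]{Zha25}, but it assumes an ample line bundle. To obtain Theorem \ref{main-copy} as stated, we therefore prove the following.

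\begin{theorem}[Theorem \ref{azumaya}]\label{azumaya-copy}
For every smooth integral variety $X$ over a field of characteristic $0$, one has $\braz(X)=\br(X)$.
\end{theorem}

This case of Grothendieck's question on the Brauer map is recorded as open in \cite[Introduction]{dJLS}, and we know of no earlier proof. We assume only the case of smooth affine varieties. The last step of our argument is borrowed from de Jong \cite{dJ}.

Section 2 expresses the abelianization map as a connecting map. Section 3 proves the two inclusions above. These two sections replace the whole argument of \cite{Zha25} apart from its citation of Gabber's theorem. Section 4 proves Theorem \ref{azumaya-copy}, independently of what precedes it, and concludes.

\section{Abelian Galois cohomology through a central extension}

\subsection{Notations}\,

Cohomology is \'etale or Galois cohomology. In Sections 2 and 3, $X$ is a smooth and geometrically integral $k$-variety, and $K$ is any field containing $k$. For a continuous Galois 1-cochain $c$, put $(dc)_{\sigma,\tau}=c_\sigma\cdot{}^\sigma c_\tau\cdot c_{\sigma\tau}^{-1}$.

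An element of $\ZA(X)$ is a family $x=(x_v)_{v\in\Omega_k}$ of 0-cycles $x_v=\sum_P n_PP$ on $X_{k_v}$, all of the same degree. For almost all $v$, each point $P$ in the support of $x_v$ is required to extend to an $\cO_{k(P)}$-point of a fixed model of $X$. For a $k$-group $M$ of multiplicative type and $\xi\in\rH^2(X,M)$, put
\[
(\xi,x_v)=\sum_Pn_P\,\Cor_{k(P)/k_v}(\xi(P))\in\rH^2(k_v,M).
\]
In this notation, $\langle\alpha,x\rangle_{\mathrm{BM}}=\sum_v\inv_v(\alpha,x_v)$ for $\alpha\in\br(X)$.

\subsection{The abelianization map}\,

Let $G$ be a connected reductive $k$-group with center $Z$. Let $\psi:G^{sc}\rightarrow G$ be the simply connected covering of its derived group, so that $Z^{sc}=\psi^{-1}(Z)$ is the center of $G^{sc}$. Borovoi \cite[Sections 2 and 3]{Bor98} defines
\[
\rH^1_{\ab}(K,G)=\mathbb H^1(K,Z^\bullet),\qquad Z^\bullet=[Z^{sc}\xrightarrow{\psi}Z]\ \text{ in degrees }-1,0.
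\]
Restriction and corestriction are those of Galois hypercohomology. A class is represented by a pair $(a,z)$, where $a$ is a 2-cocycle in $Z^{sc}$, $z$ is a 1-cochain in $Z$, and $\psi(a)\,dz=1$.

Any 1-cocycle $g$ in $G$ can be written as $g=\psi(h)z$, with 1-cochains $h$ in $G^{sc}$ and $z$ in $Z$. Borovoi's abelianization map is
\begin{equation}\label{ab}
\ab^1:\rH^1(K,G)\rightarrow\rH^1_{\ab}(K,G),\qquad[g]\mapsto[(dh,z)].
\end{equation}
It is the identity for tori and commutes with surjective homomorphisms, so it is also the map constructed by $z$-extensions in \cite[Section 3.2]{Zha25}. For a general connected linear group, $\rH^1_{\ab}$ and $\ab^1$ are defined by first dividing by the unipotent radical.

\subsection{The abelianization map as a connecting map}\label{cover}\,

Keep $G$ reductive. Choose a surjection $q:R\rightarrow Z^\circ$ onto the identity component of $Z$, where $R$ is a quasi-trivial torus, that is, a finite product of tori $\mathrm{Res}_{k'/k}\bG_m$. For instance, take the norm map $\mathrm{Res}_{k'/k}(Z^\circ_{k'})\rightarrow Z^\circ$ for a finite extension $k'$ splitting $Z^\circ$. The homomorphism $(h,r)\mapsto\psi(h)q(r)$ gives an exact sequence
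\begin{equation}\label{ext}
1\rightarrow M\rightarrow G^{sc}\times R\rightarrow G\rightarrow1.
\end{equation}
The inverse image of $Z$ is $Z^{sc}\times R$, so $M$ is central and of multiplicative type. Hence there is a connecting map $\delta:\rH^1(S,G)\rightarrow\rH^2(S,M)$, functorial in the $k$-scheme $S$.

\begin{lemma}\label{key}
There is an exact sequence
\[
0\rightarrow\rH^1_{\ab}(K,G)\xrightarrow{\iota}\rH^2(K,M)\rightarrow\rH^2(K,R),
\]
compatible with restriction and corestriction, such that $\iota\circ\ab^1=\delta$.
\end{lemma}

\begin{proof}
Let $C^\bullet=[Z^{sc}\times R\rightarrow Z]$, in degrees $-1,0$. Its differential is surjective with kernel $M$, so $\mathbb H^1(K,C^\bullet)=\rH^2(K,M)$. Take the hypercohomology of
\[
0\rightarrow Z^\bullet\rightarrow C^\bullet\rightarrow R[1]\rightarrow0.
\]
Since $\rH^1(K,R)=0$ by Shapiro's lemma and Hilbert 90, we get the exact sequence. Its maps come from morphisms of complexes, so they commute with restriction and corestriction.

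Lift a cocycle $g$ in $G$ to a cochain $(h,r)$ in $G^{sc}\times R$. By \eqref{ab}, the class $\iota(\ab^1[g])$ is represented in $C^\bullet$ by
\[
\big((dh,1),\,q(r)\big)=\big((dh,dr),\,1\big)\cdot\big((1,dr)^{-1},\,q(r)\big).
\]
The first factor represents $\delta[g]$, and the second is the coboundary of $(1,r)$.
\end{proof}

\section{Abelianized descent obstruction for a torsor}

\begin{definition}[\cite{Zha25}]\label{def}
Let $G$ be a connected linear $k$-group and $f\in\rH^1(X,G)$. For a 0-cycle $x_v=\sum_Pn_PP$ on $X_{k_v}$, put
\[
(f,x_v)_{\ab}=\sum_Pn_P\,\Cor_{k(P)/k_v}\big(\ab^1(f(P))\big)\in\rH^1_{\ab}(k_v,G).
\]
The group $\ZA(X)^f_{\ab}$ consists of those $x\in\ZA(X)$ for which the family $((f,x_v)_{\ab})_v$ comes from $\rH^1_{\ab}(k,G)$. Its intersection over all $G$ and $f$ is $\ZA(X)^{\conn}_{\ab}$.
\end{definition}

Dividing $G$ and $f$ by the unipotent radical does not change $\ZA(X)^f_{\ab}$, so it is enough to consider reductive groups. We use the following part of the Poitou--Tate sequence.

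\begin{theorem}[\cite{Mil06}, Theorem I.4.20; \cite{Dem11}, Th\'eor\`eme 6.3]\label{PT}
Let $M$ be a $k$-group of multiplicative type. An element $(b_v)\in\bigoplus_v\rH^2(k_v,M)$ comes from $\rH^2(k,M)$ if and only if $\sum_v\inv_v(\chi_*b_v)=0$ for every $k$-homomorphism $\chi:M\rightarrow\bG_m$.
\end{theorem}

\begin{proposition}\label{one}
Let $G$ be a connected reductive $k$-group and $f\in\rH^1(X,G)$. With $M$ and $\delta$ as in Section \ref{cover}, set
\[
B_f=\{\chi_*\delta f:\chi\in\mathrm{Hom}_k(M,\bG_m)\}\subseteq\br(X).
\]
Then $\ZA(X)^f_{\ab}=\ZA(X)^{B_f}$.
\end{proposition}

\begin{proof}
Let $x\in\ZA(X)$, and put $a_v=(f,x_v)_{\ab}$ and $b_v=(\delta f,x_v)$. Lemma \ref{key} gives $\iota(a_v)=b_v$. These classes vanish for almost all $v$. Indeed, $f$ spreads out to a torsor under a smooth group scheme with connected fibres, and such a torsor is trivial at integral points by Lang's theorem and Hensel's lemma.

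We have $\sum_v\inv_v(\chi_*b_v)=\langle\chi_*\delta f,x\rangle_{\mathrm{BM}}$. By Theorem \ref{PT}, $x$ is therefore orthogonal to $B_f$ if and only if $(b_v)$ comes from $\rH^2(k,M)$.

If $(a_v)$ comes from $a\in\rH^1_{\ab}(k,G)$, then $(b_v)$ comes from $\iota(a)$. Conversely, suppose that $(b_v)$ comes from $b\in\rH^2(k,M)$. The image of $b$ in $\rH^2(k,R)$ vanishes at every place, because $b_v=\iota(a_v)$. By Shapiro's lemma, $\rH^2(k,R)$ is a product of Brauer groups of number fields, so this image is zero by the Brauer--Hasse--Noether theorem. Thus $b=\iota(a)$ for some $a\in\rH^1_{\ab}(k,G)$. As $\iota$ is injective over each $k_v$, the class $a$ restricts to $a_v$ for every $v$.
\end{proof}

\begin{corollary}\label{sandwich}
One has $\ZA(X)^{\br}\subseteq\ZA(X)^{\conn}_{\ab}\subseteq\ZA(X)^{\braz(X)}$.
\end{corollary}

\begin{proof}
The first inclusion is immediate from Proposition \ref{one}. An Azumaya algebra of degree $n$ corresponds to some $f\in\rH^1(X,\mathrm{PGL}_n)$. With $R=1$, the sequence \eqref{ext} reads $1\rightarrow\mu_n\rightarrow\mathrm{SL}_n\rightarrow\mathrm{PGL}_n\rightarrow1$. The class of the algebra is the image of $\delta f$ under $\mu_n\hookrightarrow\bG_m$, so it lies in $B_f$. This gives the second inclusion.
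\end{proof}

\begin{remark}
We will not need it, but Proposition \ref{one} also recovers \cite[Theorem 4.3]{Zha25}, where $B_f$ is replaced by the kernel of $f^*:\br(X)\rightarrow\br(Y)$. By \cite[Theorem 2.8]{BD13}, this kernel consists of the images of $f$ under the connecting maps of the central extensions of $G$ by $\bG_m$. These extensions are classified by $\pic(G)$ \cite[Corollaire 5.7]{CT08}, which is unchanged on dividing by the unipotent radical. For $G$ reductive, they split over $G^{sc}\times R$, since $\pic(G^{sc}\times R)=0$. So they are the push-outs of \eqref{ext} along characters of $M$, and the kernel is $B_f$.
\end{remark}

\section{Azumaya algebras on a smooth variety}

In Sections 4.1--4.3, $X$ is a smooth integral variety over a field of characteristic 0 and $\alpha\in\br(X)$. All sheaves are coherent, a vector bundle is a locally free sheaf, and the power $N^a$ is the direct sum of $a\geq1$ copies of $N$.

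\subsection{Twisted sheaves and basic open subsets}\,

A \emph{twisted sheaf} is a sheaf of weight 1 on a fixed $\bG_m$-gerbe of class $\alpha$. Sheaves not called twisted are ordinary sheaves. We use the following standard facts \cite[Section 3.1]{Lie08}.
\begin{itemize}
\item If $F,F'$ are twisted and $N$ is ordinary, then $F\otimes N$ and $\sHom(N,F)$ are twisted, while $\sHom(F,F')$ is ordinary.
\item A twisted sheaf on an open subset extends to a twisted sheaf on $X$.
\item The class $\alpha$ lies in $\braz(X)$ if and only if $X$ carries a twisted vector bundle of positive rank.
\end{itemize}

\begin{theorem}[\cite{Hoo80}; see also \cite{Gab81}]\label{affine}
If $U$ is a smooth affine variety, then $\braz(U)=\br(U)$.
\end{theorem}

Cover $X$ by finitely many non-empty affine open subsets $X_j$. As $X$ is separated and regular, $X\setminus X_j$ is the support of an effective Cartier divisor $D_j$ \cite[21.12.7]{EGA}. Let $\Lambda\subseteq\pic(X)$ be the subgroup generated by the $\cO(D_j)$. Call a non-empty affine open subset $U$ \emph{basic} if every member of $\Lambda$ is trivial on $U$, and $X\setminus U$ is the support of an effective divisor $D$ with $\cO(D)\in\Lambda$.

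Basic open subsets form a basis of the topology. Indeed, the principal open subset of $X_j$ defined by a non-zero function $g$ is the complement of $\mathrm{div}(g)+nD_j$ for large $n$, and it is basic once it is small enough to trivialize the finitely many generators of $\Lambda$. This basis property is all that we use about $\Lambda$. It persists on any non-empty open subset $X'\subseteq X$ with the restriction of $\Lambda$, since basic open subsets of $X$ contained in $X'$ are basic in $X'$.

Let $U$ be basic, and let $F,F'$ be sheaves on $X$, both ordinary or both twisted. Clearing the poles along $D$ of a section of $\sHom(F,F')$ shows:
\begin{equation}\label{poles}
\text{every map }F|_U\rightarrow F'|_U\text{ extends to a map }F\rightarrow F'\otimes L\text{ with }L\in\Lambda.
\end{equation}
Here $L=\cO(nD)$, with its canonical trivialization on $U$. Taking $F$ free and letting $U$ run through a finite cover, we recover Kleiman's observation that every ordinary sheaf on $X$ is a quotient of a vector bundle.

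\subsection{Extension of ordinary sheaves}\,

Fix a basic open subset $U$, a subset $T\subseteq U$ which is closed in $X$, and a sheaf $N$ on $U$ which is locally free on $U\setminus T$. Call a sheaf on $U$ \emph{extendable} if it is isomorphic to the restriction of a sheaf on $X$ which is locally free on $X\setminus T$.

\begin{lemma}\label{stable}
There is a vector bundle $V$ on $X$ such that $N\oplus V|_U$ is extendable.
\end{lemma}

\begin{proof}
Choose any sheaf $\widetilde N$ on $X$ restricting to $N$. We use induction on the largest projective dimension of its stalks, which is at most $\dim X$. If $\widetilde N$ is locally free, take $V=0$. Otherwise write $\widetilde N=P/N'$ with $P$ a vector bundle. The induction hypothesis applies to $N'$. It gives a vector bundle $V'$ and a sheaf $E$ on $X$, locally free off $T$, with $E|_U\simeq(N'\oplus V')|_U$. By \eqref{poles}, the inclusion $E|_U\rightarrow(P\oplus V')|_U$ extends to a map $u:E\rightarrow Q$ to a vector bundle. The cokernel of $u$ on $U$ is $N$.

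On $U\setminus T$, the injection $u$ is locally split, so $u^\vee$ is surjective there. Hence there is a subsheaf $J\subseteq E^\vee$ equal to the image of $u^\vee$ on $U$ and to $E^\vee$ on $X\setminus T$. Choose a vector bundle $V$ with a surjection $V^\vee\rightarrow J$, and let $w:E\rightarrow V$ be the transposed map. Consider the cokernel of
\[
(u,w):E\rightarrow Q\oplus V.
\]
On $X\setminus T$, the map $w$ is the inclusion of a subbundle. So is $(u,w)$, and the cokernel is locally free there. On the affine scheme $U$, the map $V^\vee\rightarrow J$ lifts to $Q^\vee$, so $w=\lambda u$ for some $\lambda:Q|_U\rightarrow V|_U$. An automorphism of $(Q\oplus V)|_U$ then carries $(u,w)$ to $(u,0)$, whose cokernel is $N\oplus V|_U$.
\end{proof}

The next lemma removes the summand $V$.

\begin{lemma}\label{power}
If $\cO_U$ is a direct summand of a power of $N$, then some power of $N$ is extendable.
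\end{lemma}

\begin{proof}
We may assume $U\neq X$. By Lemma \ref{stable}, there is a sheaf $E$ on $X$, locally free off $T$, with $E|_U\simeq N\oplus V|_U$. As $V|_U$ is a direct summand of a free sheaf, the hypothesis gives $N^c\simeq V|_U\oplus C_0$ for some $c\geq1$ and some sheaf $C_0$ on $U$. Put $A=V^{c+1}$ and $B=E^c$. Then
\[
B|_U\simeq A|_U\oplus C_0.
\]
Put $U_0=U$, and write $X\setminus T$ as a union of basic open subsets $U_1,\dots,U_r$ on which $A$ and $B$ are free. The rank of $A$ is at most that of $B$. So for each $0\leq i\leq r$ we have a split injection $\phi_i:A|_{U_i}\rightarrow B|_{U_i}$ with a complement $C_i$, and $C_i$ is free for $i\geq1$. By \eqref{poles}, extend $\phi_i$ to a map $A\rightarrow B\otimes L_i$ with $L_i\in\Lambda$. Set $W=L_0\oplus\dots\oplus L_r$ and $n=cr$. The map $(\phi_i):A\rightarrow B\otimes W$ and multiplication in the symmetric algebra give
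\[
\Phi:A\otimes\Sym^{n-1}W\rightarrow B\otimes\Sym^nW.
\]

We compute its cokernel on $U_i$. There each $L_j$ has a generator $y_j$, with $y_i$ the canonical one, and $\Phi$ is multiplication by $\sum_j\phi_jy_j$ on homogeneous polynomials in $y_0,\dots,y_r$. Let $\Sigma\subseteq\Sym^nW|_{U_i}$ be spanned by the monomials not involving $y_i$. Multiplication by $\phi_iy_i$ alone is a split injection with complement
\[
(C_i\otimes y_i\,\Sym^{n-1}W)\oplus(B\otimes\Sigma).
\]
The other terms of $\Phi$ have lower degree in $y_i$, so by triangularity this is also a complement to the image of $\Phi$. Counting monomials, we get
\[
\mathrm{Coker}(\Phi)|_{U_i}\simeq C_i^s\oplus B^t|_{U_i},\qquad s=\binom{n+r-1}{r},\quad t=\binom{n+r-1}{r-1}.
\]
For $i\geq1$ this is free, so $\mathrm{Coker}(\Phi)$ is locally free off $T$. Finally $s/t=n/r=c$, so on $U$ the cokernel is
\[
C_0^{ct}\oplus(V^{c+1}|_U\oplus C_0)^t\simeq(V|_U\oplus C_0)^{(c+1)t}\simeq N^{c(c+1)t}.\qedhere
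\]
\end{proof}

If $N$ is a vector bundle of positive rank, then generators of $N^\vee$ give a surjection from a power of $N$ onto $\cO_U$, which splits. Lemma \ref{power} with $T=\emptyset$ then shows that a power of $N$ extends to a vector bundle on $X$.

\subsection{Gluing of twisted vector bundles}\,

In \cite{dJ}, the singularities of twisted sheaves $F_i$ are cancelled by mapping a direct sum of copies of the $F_i$ onto their tensor product and taking the kernel. We do the same. To keep the tensor product twisted by $\alpha$, we use the lemmas above to replace all factors but one by ordinary sheaves.

\begin{theorem}\label{azumaya}
For every smooth integral variety $X$ over a field of characteristic $0$, one has $\braz(X)=\br(X)$.
\end{theorem}

\begin{proof}
We show by induction on $m$ that every union of $m$ basic open subsets $U_1,\dots,U_m$ carries a twisted vector bundle of positive rank. For $m=1$ this is Theorem \ref{affine}. Let $m\geq2$, and replace $X$ by the union. The closed set
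\[
T_i=X\setminus\bigcup_{j\neq i}U_j
\]
lies in $U_i$ and meets no other $U_j$. By induction, $X\setminus T_i$ carries a twisted vector bundle of positive rank, which we extend to a twisted sheaf $F_i$ on $X$. Thus $F_j$ is locally free on $U_i$ whenever $j\neq i$. For $i\geq2$, the ordinary sheaf $N_i=\sHom(F_1,F_i)|_{U_i}$ is locally free of positive rank off $T_i$.

\emph{Step 1. We may assume that $\cO_{U_i}$ is a direct summand of $N_i$.} By Lemma \ref{stable}, there is a sheaf $E$ on $X$, locally free off $T_i$, such that $N_i$ is a direct summand of $E|_{U_i}$. Replace $F_i$ by $\sHom(E,F_i)$, which is still locally free of positive rank off $T_i$. This replaces $N_i$ by $\sHom(E|_{U_i},N_i)$, of which $\sEnd(N_i)$ is a direct summand. An endomorphism of a finite module over a normal domain has its generic trace in that domain, since its eigenvalues are integral. So the trace divided by the rank splits $\cO_{U_i}\rightarrow\sEnd(N_i)$.

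\emph{Step 2. One twisted sheaf with the singularities of all the $F_i$.} For $i\geq2$, Lemma \ref{power} now gives a sheaf $E_i$ on $X$, locally free off $T_i$, with $E_i|_{U_i}\simeq N_i^{a_i}$. Consider the twisted sheaf
\[
H=F_1\otimes E_2\otimes\dots\otimes E_m.
\]
For every $i$ we have $H|_{U_i}\simeq F_i|_{U_i}\otimes P_i$, where $P_i$ is an ordinary vector bundle of positive rank on $U_i$. Explicitly,
\[
P_1=\bigotimes_{j\geq2}E_j|_{U_1},\qquad P_i=\sEnd(F_1|_{U_i})^{a_i}\otimes\bigotimes_{j\neq1,i}E_j|_{U_i}\quad(i\geq2).
\]
By the case $T=\emptyset$ of Lemma \ref{power}, there are vector bundles $V_i$ on $X$ with $V_i|_{U_i}\simeq P_i^a$. After taking further powers, $a$ is the same for all $i$. Then $F_i\otimes V_i$ and $H^a$ are isomorphic on $U_i$.

\emph{Step 3. Cancellation.} By \eqref{poles}, after tensoring $V_i$ with a member of $\Lambda$, this isomorphism extends to a map $\theta_i:F_i\otimes V_i\rightarrow H^a$ on $X$. Let $F$ be the kernel of
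\[
\sum_i\theta_i:\bigoplus_{i=1}^mF_i\otimes V_i\rightarrow H^a.
\]
On $U_i$ the map $\theta_i$ is an isomorphism, so projection identifies $F|_{U_i}$ with $\bigoplus_{j\neq i}(F_j\otimes V_j)|_{U_i}$. This is locally free of positive rank. Hence $F$ is a twisted vector bundle of positive rank on $X$.
\end{proof}

\subsection{Comparison of the two obstructions}\,

\begin{theorem}\label{main}
For every smooth and geometrically integral variety $X$ over a number field $k$,
\[
\ZA(X)^{\br}=\ZA(X)^{\conn}_{\ab}.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{azumaya}, the outer terms in Corollary \ref{sandwich} are equal.
\end{proof}

\begin{thebibliography}{BGN+26}

\bibitem[Bal26]{Bal26} F. Balestrieri, \emph{Connected descent and Brauer--Manin set for 0-cycles}, arXiv:2611.30562.

\bibitem[BB24]{BB24} F. Balestrieri and J. Berg, \emph{Descent and \'etale-Brauer obstructions for 0-cycles}, Int. Math. Res. Not. (2024); arXiv:2202.08120.

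\bibitem[BGN+26]{BGN26} F. Balestrieri, A. Greven, R. Newton, S. Sankar, K. Santicola and M. Trip, \emph{Refined obstructions to local-global principles for 0-cycles}, arXiv:2605.08972.

\bibitem[Bor98]{Bor98} M. Borovoi, \emph{Abelian Galois cohomology of reductive groups}, Mem. Amer. Math. Soc. \textbf{132} (1998), no.~626.

\bibitem[BD13]{BD13} M. Borovoi and C. Demarche, \emph{Manin obstruction to strong approximation for homogeneous spaces}, Comment. Math. Helv. \textbf{88} (2013), 1--54.

\bibitem[CT95]{CT95} J.-L. \CT, \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux \textbf{7} (1995), 51--73.

\bibitem[CT08]{CT08} J.-L. \CT, \emph{R\'esolutions flasques des groupes lin\'eaires connexes}, J. Reine Angew. Math. \textbf{618} (2008), 77--133.

\bibitem[CTS21]{CTS21} J.-L. \CT\ and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

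\bibitem[dJ]{dJ} A. J. de Jong, \emph{A result of Gabber}, preprint, available on the author's web page.

\bibitem[dJLS21]{dJLS} A. J. de Jong, M. Lieblich and M. Shin, \emph{Locally free twisted sheaves of infinite rank}, arXiv:2109.04444.

\bibitem[Dem11]{Dem11} C. Demarche, \emph{Suites de Poitou--Tate pour les complexes de tores \`a deux termes}, Int. Math. Res. Not. (2011), 135--174.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES \textbf{32} (1967).

\bibitem[Gab81]{Gab81} O. Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. \textbf{844}, Springer, 1981, 129--209.

\bibitem[Har02]{Har02} D. Harari, \emph{Groupes alg\'ebriques et points rationnels}, Math. Ann. \textbf{322} (2002), 811--826.

\bibitem[Hoo80]{Hoo80} R. T. Hoobler, \emph{A cohomological interpretation of Brauer groups of rings}, Pacific J. Math. \textbf{86} (1980), 89--92.

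\bibitem[Kot86]{Kot86} R. E. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[Lie08]{Lie08} M. Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. \textbf{144} (2008), 1--31.

\bibitem[Mil06]{Mil06} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem[Zha25]{Zha25} H. Zhang, \emph{Abelianized descent obstruction for 0-cycles}, arXiv:2506.22980.

\end{thebibliography}

\end{document}
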